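\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SO}{\mathrm{SO}(3)}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\let\<\langle
\let\>\rangle

\begin{document}

\title[Yang--Mills connections of charge one on flat tori]{Interaction energy and Yang--Mills connections of charge one on flat four-tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a flat four-dimensional torus and let $P\to T$ be the $\SU$-bundle with second Chern number $1$ or $-1$. It is known that $P$ carries no instanton, so that the Yang--Mills energy has no minimum on $P$. We show that $P$ nevertheless carries a smooth Yang--Mills connection when $T$ is the standard torus $\R^4/\Z^4$, and also when $T$ is sufficiently elongated. In particular, the Yang--Mills analogue of the Eells--Wood theorem on harmonic maps of degree one is false. The proof rests on a strict energy inequality in a class of symmetric connections. On the standard torus this inequality follows from the sign of a quantity built from the Green function of a flat bundle, which we call the interaction energy.
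\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T=\R^4/\Lambda$ be an oriented flat torus and let $A$ be a connection on a principal $\SU$-bundle over $T$, with curvature $F_A=F_A^++F_A^-$. We use the norm $|X|^2=-\tr X^2$ on $\su$ and define the energy and the charge of $A$ by
$$\E(A)=\frac1{8\pi^2}\int_T|F_A|^2,\qquad k(A)=\frac1{8\pi^2}\int_T\big(|F_A^-|^2-|F_A^+|^2\big).$$
The charge is the second Chern number, and it classifies the bundle. The critical points of $\E$ are the Yang--Mills connections, i.e.\ the solutions of
\begin{equation}\label{ym}
d_A^*F_A=0.
\end{equation}
We have $\E\geq|k|$, with equality exactly for the instantons, i.e.\ the self-dual and anti-self-dual connections. Taubes \cite{T2} constructed instantons of every sufficiently large charge on any closed oriented four-manifold. On flat tori they have been studied by means of the Fourier--Mukai--Nahm transform \cite{Mu,Sk,BvB}, which gives the following obstruction.

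\begin{thm}[see \cite{BvB}]\label{old}
A flat four-torus carries no instanton of charge $\pm1$.
\end{thm}

The infimum of $\E$ in charge $\pm1$ is equal to $1$. It is therefore not attained, and the direct method \cite{Se} produces only a flat connection on another bundle. The problem is then to decide whether \eqref{ym} has any solution of charge $\pm1$. The corresponding question in dimension two has a negative answer. There is no holomorphic map of degree one from a two-torus to the round sphere, and Eells and Wood \cite{EW} proved that there is no harmonic map of degree one either.

Solutions of \eqref{ym} which are not instantons are known on $S^4$ \cite{SSU,SS}, and on $S^2\times S^2$ and $S^1\times S^3$ \cite{Wg,P1}. On flat tori there are the reducible connections of constant curvature, but their charge is even. To our knowledge, no solution of charge $\pm1$ has been obtained on any flat torus. We prove that such solutions exist.

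\begin{thm}\label{main1}
On the standard torus $\R^4/\Z^4$, each of the $\SU$-bundles of charge $1$ and $-1$ carries a smooth Yang--Mills connection $A$ with $1<\E(A)<3$.
\end{thm}

The proof uses an isometry of order eight. The next result needs no special symmetry of the lattice. Let $\ell_1\leq\ell_2\leq\ell_3\leq\ell_4$ denote the successive minima of $\Lambda$.

\begin{thm}\label{main2}
There is a universal constant $\kappa$ such that the conclusion of Theorem~\ref{main1} holds on every flat torus with $\ell_4\geq\kappa\,\ell_2$.
\end{thm}

This covers an open set of flat tori, which contains the product of any flat three-torus with a sufficiently long circle. By Theorem~\ref{old}, none of these solutions is an instanton. They are irreducible, since the intersection form of $T$ is even.

We obtain them as limits of the Yang--Mills flow started at a symmetric test connection. If the energy of the test connection lies strictly below a certain threshold, the symmetry prevents the charge from being lost. For Theorem~\ref{main1} we attach three small instantons to a flat connection and join their tails by a Green function, in the manner of Schoen's test functions for the Yamabe problem \cite{Sc}. The first correction to the energy is the \emph{interaction energy} of Section~\ref{sec.int}. It is the sum of a nonnegative term, which is the obstruction coming from harmonic two-forms in \cite{T2}, and of the dipole interaction between instantons of opposite charge, which is well known on $\R^4$ \cite{CDG} and appears in Taubes' Morse theory \cite{T3}. The point is to find a configuration for which the second term dominates and whose symmetry forbids the escape of a single instanton. For Theorem~\ref{main2} we attach one instanton to a non-flat connection. That this can cost less than one unit of energy is an idea of Taubes \cite{T1}, see also \cite{IM}. Equivariant variational methods for \eqref{ym} were developed in \cite{P2,Wg}.

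We do not settle the problem for all flat tori. For an arbitrary lattice, Proposition~\ref{general} shows that a solution of charge one exists unless the self-dual curvature of a certain non-flat Yang--Mills connection vanishes at fourteen or more of the sixteen half-periods. We do not know whether this can happen.

\section{The interaction energy}\label{sec.int}

From now on, the structure group $K$ is $\SU$ or $\SO$, and all $\SO$-bundles have $w_2=0$. A connection on such a bundle lifts to an $\SU$-connection with the same curvature. We identify $\SU$ with the unit quaternions. The Laplacian $\Delta$ is nonnegative. We write $e_1,\dots,e_4$ for the standard basis, identified with its dual basis, $e_{\alpha\beta}=e_\alpha\wedge e_\beta$, and $\iota_\alpha$ for contraction with $e_\alpha$. Under an integral sign, the wedge product of $\su$-valued forms includes the inner product of $\su$.

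\subsection{Instantons and their moments}

On $\R^4=\HH$, the standard instanton of charge $1$ and scale $\lambda$ is $\im(\bar x\,dx)/(\lambda^2+|x|^2)$, see \cite[Section~3.4]{DK}. Outside the origin it is gauge equivalent to $\lambda^2\im(x\,d\bar x)/(|x|^2(\lambda^2+|x|^2))$. We write the latter form as
\begin{equation}\label{inst}
a_m=\frac{|x|^2}{\lambda^2+|x|^2}\,t_m,\qquad t_m=\frac{\iota_xm}{2\pi^2|x|^4}=d^*(G_0\,m),\qquad G_0=\frac1{4\pi^2|x|^2},
\end{equation}
where $m=\pi^2\lambda^2\,dx\wedge d\bar x\in\Lambda^+\otimes\su$. Applying orthogonal transformations of $\R^4$ and rotations of $\su$, we obtain instantons $a_m$ with
\begin{equation}\label{moment}
m=4\pi^2\lambda^2(\sigma_1\tau_1+\sigma_2\tau_2+\sigma_3\tau_3),
\end{equation}
where $(\sigma_a)$ and $(\tau_a)$ are orthonormal bases of $\Lambda^\pm$ and of $\su$. We call these elements $m$ \emph{moments}. The only constraint on the two bases is one of orientation. Thus, for arbitrary orthonormal bases, \eqref{moment} is a moment after possibly changing the sign of its third term. If $m\in\Lambda^\pm\otimes\su$, then $a_m$ has charge $\pm1$.

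Let $P\to T$ be a bundle. Suppose that a connection is defined on $P$ outside finitely many points, and has the form $a_m$ near each of them in a local trivialization of $P$. It then extends smoothly to a new bundle over $T$, and each point changes the charge by $\pm1$. We say that instantons have been \emph{attached} at these points.

\subsection{Green function of a flat bundle}

Let $A_0$ be a flat connection on $P\to T$, and let $d$ denote the exterior derivative on forms with values in the adjoint bundle. The Green function $G(x,y)$ of this bundle satisfies
$$\Delta_xG(x,y)=\delta_y\,\mathrm{Id}-\Pi(x,y),$$
where $\Pi$ is the kernel of the $L^2$-projection onto parallel sections. In parallel trivializations $G$ depends only on $x-y$, and $G(x,y)-G_0(x-y)\,\mathrm{Id}$ is smooth near the diagonal.

A \emph{configuration} is a finite family of distinct points $x_j\in T$ together with moments $m_j$ at these points. To a configuration we associate the one-form
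$$b=d^*\sum_jG(\cdot,x_j)\,m_j.$$
Outside the points $x_j$ we have $d^*db=\Delta b=0$. In coordinates centered at $x_j$,
\begin{equation}\label{expansion}
b=t_{m_j}+h_j,
\end{equation}
where $h_j$ is smooth and $d^*dh_j=0$.

\subsection{Definition and first properties of the interaction energy}

\begin{defn}
The \emph{interaction energy} of the configuration is
$$W=-\sum_j\<dh_j(x_j),m_j\>.$$
\end{defn}

Let $J^\pm$ be the set of those $j$ for which $m_j$ has values in $\Lambda^\pm$. Let $M^\pm$ be the sum over $j\in J^\pm$ of the components of $m_j$ along the parallel sections of the adjoint bundle.

\begin{prop}\label{formula}
We have
$$W=\frac{|M^+|^2+|M^-|^2}{2\Vol(T)}+2\sum_{j\in J^+}\sum_{l\in J^-}I_{jl},$$
where, with derivatives taken in the first variable,
$$I_{jl}=\sum_{\alpha,\beta}\big\<\partial_\alpha\partial_\beta G(x_l,x_j)\,\iota_\beta m_j,\iota_\alpha m_l\big\>.$$
\end{prop}

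\begin{proof}
For a function $f$ and constant real two-forms $\phi,\phi'$, we have
$$-\<dd^*(f\phi),\phi'\>=\sum_{\alpha,\beta}\partial_\alpha\partial_\beta f\,\<\iota_\beta\phi,\iota_\alpha\phi'\>.$$
Suppose that $\phi,\phi'$ lie both in $\Lambda^+$ or both in $\Lambda^-$. Then the symmetric part of $\<\iota_\beta\phi,\iota_\alpha\phi'\>$ is $\frac12\delta_{\alpha\beta}\<\phi,\phi'\>$, and the right-hand side is $-\frac12\Delta f\,\<\phi,\phi'\>$. We apply this to the entries of $G$, and to those of its regular part on the diagonal. In both cases the Laplacian is $-\Pi$, which gives the first term. Each pair of opposite type contributes twice, with equal values since $G(x,y)^*=G(y,x)$.
\end{proof}

\subsection{An example on the standard torus}\label{sec.example}

Let $T=\R^4/\Z^4$ and let $\gamma$ be the rotation
$$e_1\mapsto e_2\mapsto e_3\mapsto e_4\mapsto-e_1.$$
It has order $8$, and its eigenvalues are $\zeta^{\pm1},\zeta^{\pm3}$ with $\zeta=e^{i\pi/4}$. Since $\det(1-\gamma)=2$, it has exactly two fixed points in $T$, namely
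$$0\qquad\text{and}\qquad c=(\tfrac12,\tfrac12,\tfrac12,\tfrac12).$$

Fix an orthonormal basis $(\tau_a)$ of $\su$ and let $R\in\SO$ be the rotation by $\pi$ about $\tau_3$. The parity of $v_1+\dots+v_4$ is invariant under $\gamma$. Hence there is a homomorphism $\Z^4\rtimes\<\gamma\>\to\SO$ which sends $\gamma$ and each translation $e_\alpha$ to $R$. It defines a flat $\SO$-connection $A_0$ on $T$ together with an action of $\<\gamma\>$. We have $w_2=0$, because the four holonomies admit commuting lifts to $\SU$. As $\gamma c+e_1=c$, we see that
\begin{equation}\label{isotropy}
\text{$\gamma$ acts by $R$ on the fiber over $0$, and trivially on the fiber over $c$.}
\end{equation}

Consider the orthonormal bases of $\Lambda^\pm$ given by
$$\phi^\pm=\frac{e_{12}\pm e_{34}}{\sqrt2},\qquad\psi^\pm=\frac{e_{14}\pm e_{23}}{\sqrt2},\qquad\omega^\pm=\frac{e_{13}\mp e_{24}}{\sqrt2}.$$
The action of $\gamma$ is
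$$(\phi^+,\psi^+,\omega^+)\mapsto(\psi^+,\phi^+,-\omega^+),\qquad(\phi^-,\psi^-,\omega^-)\mapsto(-\psi^-,\phi^-,\omega^-).$$
At the points $x_0=0$ and $x_1=q=(\frac12,0,\frac12,0)$ we place
\begin{align*}
m_0&=2\Big(\frac{\phi^+-\psi^+}{\sqrt2}\,\tau_1+\omega^+\tau_2\pm\frac{\phi^++\psi^+}{\sqrt2}\,\tau_3\Big),\\
m_1&=-\frac{\phi^-+\psi^-}{\sqrt2}\,\tau_1+\frac{\phi^--\psi^-}{\sqrt2}\,\tau_2\pm\omega^-\tau_3,
\end{align*}
where each sign is chosen so that we get a moment. The element $m_0$ is fixed by $\gamma\otimes R$. The stabilizer of $q$ is generated by $x\mapsto\gamma^2x+e_1$. This map acts by $\gamma^2\otimes R$, which fixes $m_1$. Adding the moment $m_2=(\gamma\otimes R)m_1$ at $x_2=\gamma q$, we therefore obtain a $\gamma$-invariant configuration of total charge $1-2=-1$.

\begin{prop}\label{negative}
This configuration has negative interaction energy.
\end{prop}

\begin{proof}
The parallel sections are the multiples of $\tau_3$. Since $\gamma$ fixes $\omega^-$, we have $|M^+|=|M^-|=2$. By symmetry $I_{02}=I_{01}$, so that
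$$W=4+4I_{01}.$$
The Green function is diagonal. It acts on $\tau_3$ by the periodic scalar Green function $G_{\rm p}$, and on $\tau_1,\tau_2$ by the scalar Green function $G_{\rm a}$ which is antiperiodic in each variable. Both are even in each variable.

The function $G_{\rm p}(q+y)$ is even in each $y_\alpha$, so its Hessian at $y=0$ is diagonal. As $\<\iota_\alpha(\phi^++\psi^+),\iota_\alpha\omega^-\>=0$ for each $\alpha$, the $\tau_3$-components do not contribute to $I_{01}$.

The function $G_{\rm a}(q+y)$ is odd in $y_1$ and in $y_3$, and even in $y_2$ and in $y_4$. The only second derivative which can be nonzero at $y=0$ is thus $g=\partial_1\partial_3G_{\rm a}(q)$. The $\tau_2$-components do not contribute, since $\iota_1\omega^+,\iota_3\omega^+$ lie in the span of $e_1,e_3$, whereas $\iota_1$ and $\iota_3$ map $\phi^-,\psi^-$ into the span of $e_2,e_4$. The $\tau_1$-components $\sigma$ of $m_0$ and $\sigma'$ of $m_1$ satisfy
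$$\iota_1\sigma=e_2-e_4=-2\iota_3\sigma',\qquad\iota_3\sigma=e_2+e_4=-2\iota_1\sigma'.$$
Hence $I_{01}=-2g$ and
$$W=4-8g.$$

It remains to show that $g>\frac12$. The antiperiodic heat kernel on the line is
$$\theta(t,x)=(4\pi t)^{-1/2}\sum_{n\in\Z}(-1)^ne^{-(x-n)^2/4t},$$
and $G_{\rm a}(x)=\int_0^\infty\prod_\alpha\theta(t,x_\alpha)\,dt$. With $z=e^{-1/4t}$ this gives
\begin{align*}
g&=\int_0^\infty\partial_x\theta(t,\tfrac12)^2\,\theta(t,0)^2\,dt\\
&=\int_0^\infty\frac{e^{-1/8t}}{64\pi^2t^4}\,(1-3z^2+5z^6-\cdots)^2\,(1-2z+2z^4-\cdots)^2\,dt.
\end{align*}
The integrand is nonnegative. For $t\leq\frac1{12}$ we have $z\leq e^{-3}<\frac1{20}$. Both series are then alternating with decreasing terms, and the product of their squares is at least $(1-\frac3{400})^2(\frac9{10})^2>\frac34$. Substituting $u=1/8t$, we obtain
$$g\geq\frac6{\pi^2}\int_{3/2}^\infty u^2e^{-u}\,du=\frac{87}{2\pi^2}\,e^{-3/2}>0.9.$$
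\end{proof}

\subsection{Symmetries and loss of charge}

Let $\Gamma$ be a finite group of orientation preserving isometries of $T$. A \emph{$\Gamma$-connection} is a smooth connection together with a lift of the action of $\Gamma$ to the bundle which preserves the connection.

An isomorphism $g$ between two smooth connections $A,A'$ satisfies locally $dg=gA'-Ag$. Consequently, if it is defined on a punctured ball, it is Lipschitz and extends smoothly across the center. In particular, if instantons are attached in a $\Gamma$-invariant way, the result is a $\Gamma$-connection.

Let $P,P'$ be bundles over a ball $B$. An isomorphism $g:P'\to P$ over $\partial B$ is given, in trivializations over $B$, by a map $\partial B\to K$. This map lifts to $\SU$, and so has a degree. We orient $\SU$ so that the Chern--Simons formula reads as follows: if $g^*A=A'$ on $\partial B$, then the charge of $A$ in $B$ exceeds that of $A'$ by $\deg g$.

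\begin{lem}\label{degree}
Let $\gamma$ be a rotation of $B$ with eigenvalues $\zeta^{\pm1},\zeta^{\pm p}$, where $\zeta=e^{2\pi i/n}$ and $p$ is prime to $n$. Let $\<\gamma\>$ act on $P$ and $P'$, and let $g:P'\to P$ be an isomorphism over $\partial B$ which commutes with the actions up to a sufficiently small uniform error.

Assume that on one of the two central fibers, $\gamma$ acts by the image in $K$ of an integer power of $\zeta$, up to conjugation. Then the same holds on the other one, and the exponents $a$ for $P$ and $a'$ for $P'$ can be chosen so that
$$p\deg g\equiv\delta\,(a^2-a'^2)\mod n,$$
where the sign $\delta$ depends only on $\gamma$.
\end{lem}

\begin{proof}
We trivialize both bundles by radial parallel transport for invariant connections. The actions become constant. Hence the lift of $g$ to $\SU$ satisfies approximately $g(\gamma y)=u\,g(y)\,v^{-1}$, where $u,v\in\SU$ are suitable lifts of the actions on the central fibers. One of the two lifts can be prescribed, and $u^n,v^n\in\{\pm1\}$. Iterating $n$ times shows that $u^n=v^n$. After a change of frames we may thus assume that $u=\zeta^a$ and $v=\zeta^{a'}$.

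The normalization of $\sum_{l=0}^{n-1}u^{-l}g(\gamma^ly)v^l$ is homotopic to $g$ and is exactly equivariant. On the target $\HH=\C\oplus\C j$ the action has weights $a-a'$ and $a+a'$. The action on $\partial B$ is free, so the degrees of any two equivariant maps are congruent modulo $n$ \cite{Ol}. We compare with the normalization of $(z_1,z_2)\mapsto(z_1^{r_1},z_2^{r_2})$, where $r_1,r_2>0$ satisfy $r_1\equiv a-a'$ and $pr_2\equiv a+a'$. This map has degree $r_1r_2$ for the complex orientations.
\end{proof}

We will use the lemma for $n=2$, $K=\SU$, and for $n=8$, $K=\SO$. In both cases the action on the fiber determines $a^2$ modulo $n$.

A sequence of connections $A_i$ \emph{converges in the sense of Uhlenbeck} to a smooth connection $A$, possibly on another bundle, if there are a finite set $Z$ and bundle isomorphisms $g_i$ over $T\setminus Z$ such that $g_i^*A_i\to A$ smoothly on compact subsets of $T\setminus Z$. We need the following known results.

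\begin{thm}\label{known}
On a closed Riemannian four-manifold the following holds.
\begin{enumerate}
\item \textup{(Uhlenbeck \cite{U1,U2})} A sequence of Yang--Mills connections of bounded energy has a subsequence which converges in the sense of Uhlenbeck to a Yang--Mills connection.
\item \textup{(Struwe \cite{St}, Schlatter \cite{Sl}, Waldron \cite{Wa})} The Yang--Mills flow $\partial_tA=-d_A^*F_A$ with smooth initial value has a unique smooth solution for all $t\geq0$. Its energy is nonincreasing, and along a sequence $t_i\to\infty$ it converges in the sense of Uhlenbeck to a Yang--Mills connection.
\end{enumerate}
\end{thm}

By uniqueness, the flow preserves the symmetries of its initial value.

\begin{lem}\label{loss}
Let $A_i$ be $\Gamma$-connections of charge $k$ and bounded energy which converge to $A$ in the sense of Uhlenbeck. After passing to a subsequence, the actions transported by $g_i$ converge and make $A$ a $\Gamma$-connection. Moreover, there is a $\Gamma$-invariant function $x\mapsto n_x\in\Z$ of finite support with the following properties. On a fixed small sphere about $x$, the degree of $g_i$ is $n_x$ for large $i$, and
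\begin{equation}\label{balance}
k=k(A)+\sum_xn_x,\qquad\liminf\E(A_i)\geq\E(A)+\sum_x|n_x|.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $Z$ is $\Gamma$-invariant. The transported action of $\gamma\in\Gamma$ is an isomorphism between two smoothly convergent sequences of connections on $T\setminus Z$. As $K$ is compact, a subsequence converges. The limits form an action which preserves $A$, and it extends across $Z$.

Let $B$ be a small ball about $x\in Z$. By the Chern--Simons formula and the convergence on $\partial B$, the charge of $A_i$ in $B$ minus that of $A$ is $\deg g_i|_{\partial B}+o(1)$. These degrees are bounded, so we may assume that they are equal to a constant $n_x$. It does not depend on the radius. We put $n_x=0$ outside $Z$. The charge densities of $A_i$ then converge weakly to that of $A$ plus $\sum n_x\delta_x$. This gives the invariance of $n_x$ and the first relation. The second follows by shrinking the balls, since the energy density dominates the charge density.
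\end{proof}

\begin{cor}\label{alternative}
Let $A'$ be a $\Gamma$-connection of charge $k=\pm1$ with $\E(A')<3$, and let $A$ be a limit of the flow started at $A'$ as in Theorem~\ref{known}. Then either $k(A)=k$, or the following holds: $k(A)=0$, and there is a point $x$ fixed by $\Gamma$ such that $n_x=k$ and $n_y=0$ for $y\neq x$.
\end{cor}

\begin{proof}
Put $N=\sum|n_x|$. By \eqref{balance} we have $|k(A)|+N\leq2$, $N\geq|k-k(A)|$ and $N\equiv k-k(A)\bmod2$. If $k(A)\neq k$, this forces $k(A)=0$ and $N=1$. The support of $n$ is then a single point, which is fixed by $\Gamma$.
\end{proof}

\section{The estimates}

We begin with the cost of attaching one instanton inside a ball.

\begin{lem}\label{local}
Let $B\subset\R^4$ be a ball centered at $0$, let $m$ be a moment, and put $t=t_m$. Let $h$ be a smooth $\su$-valued one-form on $\overline B$. For small $s>0$ there is a connection on $B$, with an instanton of moment $s^2m$ attached at $0$, which equals $s^2(t+h)$ near $\partial B$ and whose curvature satisfies
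\begin{equation}\label{localenergy}
\int_B|F|^2=8\pi^2+s^4\Big(\int_B|dh|^2-\int_{\R^4\setminus B}|dt|^2-\frac1{|B|}\int_B\<dh,m\>\Big)+O(s^5).
\end{equation}
The error is uniform for $h$ bounded in $C^1$, and the construction preserves the common symmetries of $m$ and $h$.
\end{lem}

\begin{proof}
Let $r$ be the radius of $B$. Since $d\iota_xm=2m$ and $|B|=\pi^2r^4/2$, Stokes' theorem gives
\begin{equation}\label{stokes1}
\int_{\partial B}t\wedge\phi=\frac1{2|B|}\int_Bm\wedge\phi
\end{equation}
for every closed two-form $\phi$ on $\overline B$. If $*m=\pm m$, then $*dt=\mp dt$ outside $0$, by the computation in the proof of Proposition~\ref{formula}. Hence
\begin{equation}\label{stokes2}
\int_{\partial B}h\wedge*dt=\mp\int_{\partial B}dh\wedge t=-\frac1{2|B|}\int_B\<dh,m\>.
\end{equation}

Put $a=a_{s^2m}$. Its scale is a constant multiple of $s$, and \eqref{inst} yields
$$\|a\|_{L^2}=O(s),\qquad\|F_a\|_{L^1(B)}=O(s^2|\log s|).$$
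For $|x|\geq r/2$ we have $a-s^2t=O(s^4)$ in $C^1$ and $F_a=s^2dt+O(s^4|x|^{-6})$.

Let $\chi$ be a radial cut-off function which vanishes for $|x|\leq r/2$ and equals $1$ near $\partial B$. Let $\eta$ be a radial cut-off function which vanishes for $|x|\leq s$, equals $1$ for $|x|\geq2s$, and satisfies $|d\eta|\leq C/s$. We take the connection
$$a+s^2\eta h+\chi\,(s^2t-a).$$
Its curvature is $F_a+s^2d_a(\eta h)+O(s^4)$, with a pointwise error. Moreover, $\|d_a(\eta h)-dh\|_{L^2(B)}=O(s)$. Therefore
$$\int_B|F|^2=\int_B|F_a|^2+2s^2\int_B\<F_a,d_a(\eta h)\>+s^4\int_B|dh|^2+O(s^5).$$
The first term is $8\pi^2-s^4\int_{\R^4\setminus B}|dt|^2+O(s^6)$. Since $d_a^*F_a=0$, the second term equals
$$2s^2\int_{\partial B}h\wedge*F_a=2s^4\int_{\partial B}h\wedge*dt+O(s^6).$$
Together with \eqref{stokes2} this proves \eqref{localenergy}.
\end{proof}

\begin{thm}\label{several}
Let $A_0$ be a flat $\Gamma$-connection on $T$, and consider a $\Gamma$-invariant configuration of $N$ points with interaction energy $W$. For small $s>0$ one can attach instantons of moments $s^2m_j$ at these points so as to obtain a $\Gamma$-connection $A_s$ with
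$$\E(A_s)=N+\frac{W}{8\pi^2}\,s^4+O(s^5).$$
\end{thm}

\begin{proof}
Choose small disjoint balls $B_j$ of equal radius about the points $x_j$, and let $U$ be the complement of their union. We put $A_s=A_0+s^2b$ on $U$, and fill in $B_j$ by Lemma~\ref{local} with $h=h_j$ from \eqref{expansion}. Write $t_j=t_{m_j}$. The curvature on $U$ is $s^2db+O(s^4)$. Since $b$, $t_j$ and $h_j$ lie in the kernel of $d^*d$,
\begin{align*}
\int_U|db|^2&=-\sum_j\int_{\partial B_j}(t_j+h_j)\wedge*(dt_j+dh_j)\\
&=\sum_j\Big(\int_{\R^4\setminus B_j}|dt_j|^2-\int_{B_j}|dh_j|^2\Big).
\end{align*}
Here the two mixed terms cancel, by \eqref{stokes1} with $\phi=*dh_j$ and by \eqref{stokes2}. Adding \eqref{localenergy}, we find that the coefficient of $s^4$ in $\int_T|F_{A_s}|^2$ is
$$-\sum_j\frac1{|B_j|}\int_{B_j}\<dh_j,m_j\>.$$
As $dh_j$ is harmonic, this equals $W$.
\end{proof}

The next statement is an equivariant version of Taubes' estimate \cite{T1}. Let $\{\pm1\}$ act on $T$ by $x\mapsto\pm x$. Its fixed points are the sixteen half-periods, which form the set $\Sigma=\frac12\Lambda/\Lambda$.

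\begin{prop}\label{single}
Let $A$ be a $\{\pm1\}$-connection with structure group $\SU$, and let $p\in\Sigma$ satisfy $F_A^+(p)\neq0$. Then one can attach an instanton of charge $1$ at $p$ so as to obtain a $\{\pm1\}$-connection $A'$ with $\E(A')<\E(A)+1$.
\end{prop}

\begin{proof}
We use the radial gauge at $p$. The only elements of square $1$ in $\SU$ are $\pm1$, so in this gauge $A$ is a one-form invariant under $x\mapsto-x$. Every $t_m$ has the same invariance. Put $F_0=F_A(p)$. The pull-back of $A$ to the ball $B_2$ of radius $2$ under $x\mapsto p+sx$ is $s^2h_s$, where $h_s=\frac12\iota_xF_0+O(s)$ in $C^1$.

Let $m\in\Lambda^+\otimes\su$ be a moment, and let $\chi$ be a radial cut-off function which equals $1$ near $\overline{B_1}$ and has support in $B_2$. We replace $s^2h_s$ by $s^2(h_s+\chi t_m)$ on $B_2\setminus B_1$ and apply Lemma~\ref{local} on $B_1$. By \eqref{stokes1},
$$2\int_{B_2\setminus B_1}\<F_0,d(\chi t_m)\>=-2\int_{\partial B_1}t_m\wedge*F_0=-\<F_0,m\>.$$
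The energy is scale invariant, so \eqref{localenergy} gives
$$8\pi^2\big(\E(A')-\E(A)-1\big)\leq s^4\big(-2\<F_0,m\>+C|m|^2\big)+O(s^5),$$
with $C$ independent of $m$. The moments of norm one span $\Lambda^+\otimes\su$, and their average under the rotations of $\su$ is zero. Hence $\<F_0,m\>>0$ for one of them. We multiply it by a small positive number, and then take $s$ small.
\end{proof}

To apply this proposition we must know that $F^+$ does not vanish. We recall from reduction theory \cite{Ca} that $\Lambda$ has a basis $v_1,\dots,v_4$, with dual basis $\xi_1,\dots,\xi_4$, such that
\begin{equation}\label{reduced}
|v_\alpha|\leq C\ell_\alpha,\qquad|\xi_\alpha|\leq C/\ell_\alpha,\qquad\Vol(T)\leq C\ell_1\ell_2\ell_3\ell_4,
\end{equation}
where $C$ is universal.

\begin{prop}\label{nonzero}
For every $C_0$ there is $\kappa$ with the following property. If $\ell_4\geq\kappa\ell_2$, and if $A$ is a non-flat Yang--Mills $\SU$-connection on $T$ with
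$$\E(A)\leq C_0\,\frac{\ell_1\ell_2}{\ell_3\ell_4},$$
then $F_A^+$ vanishes nowhere.
\end{prop}

\begin{proof}
Otherwise there are tori $T_i=\R^4/\Lambda_i$ with $\ell_2/\ell_4\to0$, and connections $A_i$ as in the statement such that $F_{A_i}^+$ has a zero. We pass to subsequences freely and distinguish two cases:
$$\text{(I)}\quad\ell_3/\ell_4\to0,\qquad\qquad\text{(II)}\quad\ell_4\leq C\ell_3.$$

\smallskip\noindent\emph{Rescaling.}
We lift $A_i$ to $\R^4$. By \eqref{reduced}, a ball of radius $r$ covers each point of $T_i$ at most $\prod_\alpha(1+Cr/\ell_\alpha)$ times. For $\ell_2\leq r\leq\ell_3$, the energy in such a ball is therefore at most $Cr^2/(\ell_3\ell_4)$. Whenever this energy is below a universal constant, Uhlenbeck's estimate \cite{U2} bounds $r^4|F|^2$ at the center by a constant times the energy. In case (I) we take $r=\ell_3$ and get $\ell_3^2\sup|F_{A_i}|\to0$. In case (II) we take for $r$ a small fixed multiple of $\ell_3$ and get $\ell_4^2\sup|F_{A_i}|\leq C$.

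Now we translate and rescale so that $\sup|F_{A_i}|=|F_{A_i}(0)|=1$. Then $\ell_3\to0$ in case (I), while $\ell_2\to0$ and $\ell_4\leq C$ in case (II). All covariant derivatives of the curvature are uniformly bounded. In the radial gauge, $A_i$ thus converges smoothly on compact sets to a Yang--Mills connection $A$ on $\R^4$ whose curvature $F$ satisfies $|F(0)|=1$.

\smallskip\noindent\emph{Symmetries of the limit.}
We pass to the limit in the deck groups, as in the theory of collapsing \cite{FY}. The lattice $\Lambda_i$ acts on $\R^4\times\SU$ by automorphisms of $A_i$. We may assume that the orbits of $(0,1)$ converge in the local Hausdorff sense. An automorphism of a connection which covers a translation is determined by its value at $(0,1)$. Any sequence of automorphisms of the $A_i$ covering bounded translations has a convergent subsequence. The limits therefore form a closed abelian subgroup $\hat L$ of the Lie group of automorphisms of $A$ covering translations. It projects onto the limit $L\subset\R^4$ of the lattices $\Lambda_i$.

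In case (I), $L$ contains the three-dimensional limit $V$ of the spaces $V_i$ spanned by $v_1,v_2,v_3$. In case (II), $L$ contains a plane $V$, and $\R^4/L$ is compact. Each $v\in V$ lifts to an element of the Lie algebra of $\hat L$. Evaluating the connection form on this lift gives a section $\Phi_v$ of the adjoint bundle with $d_A\Phi_v=-\iota_vF$. As $\hat L$ is abelian, the function $|\Phi_v|$ is $L$-invariant. By \eqref{ym} we have $d_A^*\iota_vF=0$, and hence
\begin{equation}\label{bochner}
-\Delta|\Phi_v|^2=2|\iota_vF|^2.
\end{equation}

\smallskip\noindent\emph{Case} (II).
The function $|\Phi_v|^2$ attains its maximum, so \eqref{bochner} gives $\iota_vF=0$ for all $v\in V$. In an adapted orthonormal basis we have $F=f\,e_{34}$. The Bianchi identity and \eqref{ym} show that $f$ is parallel. Thus $|F^+|^2\equiv\frac12$. A fixed ball contains a fundamental domain for every $\Lambda_i$, so $F_{A_i}^+$ has no zero for large $i$. This is a contradiction.

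\smallskip\noindent\emph{Case} (I).
Let $\nu_i\to\nu$ be unit normals to $V_i$, and put
$$S_i=2|\iota_{\nu_i}F_{A_i}|^2-|F_{A_i}|^2.$$
This is the normal-normal component of the stress-energy tensor of $A_i$, which is divergence free. Hence $S_i$ has the same mean value on all three-tori in $T_i$ parallel to $V_i$. Their diameter tends to $0$ and $dS_i$ is bounded, so the oscillation of $S_i$ on $T_i$ tends to $0$. But $S_i$ vanishes at a zero of $F_{A_i}^+$. It follows that
$$|\iota_\nu F|^2=\tfrac12|F|^2\qquad\text{on }\R^4.$$

Let $w_1,w_2,w_3$ be an orthonormal basis of $V$. The function $\rho=\sum_a|\Phi_{w_a}|^2$ depends only on the coordinate along $\nu$. From \eqref{bochner} and the Cauchy--Schwarz inequality we get
$$\rho''=2\big(2|F|^2-|\iota_\nu F|^2\big)=3|F|^2,\qquad(\rho')^2\leq4\rho\,|\iota_\nu F|^2=\tfrac23\rho\rho''.$$
Consequently $(1+\rho)^{-1/2}$ is a positive concave function on $\R$, and so it is constant. Then $F=0$, which contradicts $|F(0)|=1$.
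\end{proof}

\section{Proofs of Theorems~\ref{main1} and~\ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main1}]
We use the notation of Subsection~\ref{sec.example} and put $\Gamma=\<\gamma\>$. By Proposition~\ref{negative} and Theorem~\ref{several}, there is a $\Gamma$-connection $A'$ with structure group $\SO$ such that
$$k(A')=-1,\qquad\E(A')<3.$$

We determine its isotropy by Lemma~\ref{degree}, with $n=8$ and $p=3$. The squares modulo $8$ are $0$, $1$ and $4$. No instanton has been attached at $c$, so by \eqref{isotropy} the exponent of $A'$ at $c$ is $0$. At the origin the exponent of $A_0$ is $2$, since $R$ is the image of a conjugate of $\zeta^2$. We have attached there an instanton of charge $1$. Hence the exponent $a$ of $A'$ at the origin satisfies $3\equiv\delta(a^2-4)\bmod8$. This forces $a^2\equiv1$ and $\delta=-1$. The same sign applies at $c$, where $\gamma$ has the same linear part.

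Let $A$ be a limit of the flow started at $A'$. Lemmas~\ref{degree} and~\ref{loss} show that, modulo $8$,
$$3n_0\in\{-1,0,3\},\qquad3n_c\in\{0,1,4\}.$$
In particular $n_0\neq-1$ and $n_c\neq-1$. Since $0$ and $c$ are the only fixed points of $\Gamma$, Corollary~\ref{alternative} gives $k(A)=-1$.

The bundle of $A$ is isomorphic to that of $A_0$ outside finitely many points, so it has $w_2=0$. Thus $A$ lifts to a Yang--Mills $\SU$-connection of charge $-1$. Its energy is less than $3$ by \eqref{balance}, and greater than $1$ by Theorem~\ref{old}. Its pull-back under a reflection of $T$ has charge $1$.
\end{proof}

Now let $T$ be an arbitrary flat torus, and let $K=\SU$ and $\Gamma=\{\pm1\}$. For a $\Gamma$-connection, the involution acts on the fiber over $p\in\Sigma$ by a sign $(-1)^{\epsilon(p)}$. We call the function $\epsilon:\Sigma\cong\mathbb F_2^4\to\mathbb F_2$ its \emph{type}. By Lemma~\ref{degree} with $n=2$, attaching an instanton at $p\in\Sigma$ changes the type exactly at $p$. Likewise, in Lemma~\ref{loss} the type changes exactly at those $p\in\Sigma$ for which $n_p$ is odd.

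Let $\mathcal C$ be the set of $\Gamma$-connections of charge $0$ whose type is not an affine function, and put
$$\mu=\inf_{A\in\mathcal C}\E(A).$$

\begin{prop}\label{general}
On every flat torus we have
\begin{equation}\label{mu}
\mu\leq\frac32\qquad\text{and}\qquad\mu\leq C_0\,\frac{\ell_1\ell_2}{\ell_3\ell_4},
\end{equation}
with a universal constant $C_0$. The infimum $\mu$ is attained by a non-flat Yang--Mills connection $A_*$. If $F_{A_*}^+$ is nonzero at three or more points of $\Sigma$, then $T$ carries a Yang--Mills connection of charge $1$ and energy less than $1+\mu$.
\end{prop}

\begin{proof}
Consider the line bundle over $\R^2/\Z^2$ whose sections satisfy
$$f(x+1,y)=e^{2\pi iy}f(x,y),\qquad f(x,y+1)=f(x,y),$$
with the connection $d-2\pi ix\,dy$. The involution $f(x,y)\mapsto f(-x,-y)$ preserves this connection. It acts by $-1$ over $(\frac12,\frac12)$ and by $1$ over the three other half-periods. Let $\xi,\xi'$ be part of a basis of the dual lattice $\Lambda^*$, and let $\mathcal L$ be the pull-back of this bundle under $(\xi,\xi'):T\to\R^2/\Z^2$. The connection on $\mathcal L\oplus\mathcal L^{-1}$ has charge $0$, and its type is the product of two independent linear functions. So it lies in $\mathcal C$. Its energy is $|\xi\wedge\xi'|^2\Vol(T)$.

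Rankin's theorem $\gamma_{4,2}=\frac32$ \cite{Ra} says that $\xi,\xi'$ can be chosen so that this number is at most $\frac32$. Taking instead $\xi_3,\xi_4$ from \eqref{reduced} gives the second inequality in \eqref{mu}.

Consider a sequence in $\mathcal C$ with energies at most $\frac74$ which converges to $A$ in the sense of Uhlenbeck. We may assume that its type is constant. With $N=\sum|n_x|$, the relations \eqref{balance} give $|k(A)|+N\leq1$ and $N\equiv k(A)\bmod2$. Hence $N=0$ and $A\in\mathcal C$. We apply this first to the flows started at the members of a minimizing sequence, and obtain a minimizing sequence of Yang--Mills connections. We then apply it to this new sequence, using Theorem~\ref{known}(1). The result is a Yang--Mills connection $A_*\in\mathcal C$ with $\E(A_*)=\mu$.

A flat $\Gamma$-connection is given by a homomorphism $\Lambda\rtimes\{\pm1\}\to\SU$. The point reflections generate this group and are sent to $\pm1$. So the homomorphism takes values in $\{\pm1\}$, and the type is affine. Therefore $A_*$ is not flat.

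Let $\epsilon$ be the type of $A_*$. Call $p\in\Sigma$ \emph{good} if the function obtained by changing $\epsilon$ at $p$ differs from every affine function in at least two points. If $\epsilon$ differs from every affine function in at least three points, then all points are good. Otherwise $\epsilon$ differs from some affine function $f$ in one or two points. Distinct affine functions differ in at least eight points, so every $p$ with $\epsilon(p)=f(p)$ is good. In both cases at most two points are not good.

Under the hypothesis on $F_{A_*}^+$, there is thus a good point $p$ with $F_{A_*}^+(p)\neq0$. Proposition~\ref{single} gives a $\Gamma$-connection $A'$ of charge $1$ with
$$\E(A')<1+\mu<3,$$
whose type differs from every affine function in at least two points. Let $A$ be a limit of the flow started at $A'$, and suppose that $k(A)\neq1$. By Corollary~\ref{alternative}, we then have $k(A)=0$ and $\sum|n_x|=1$. The types of $A$ and $A'$ differ in one point only, so $A\in\mathcal C$. Now \eqref{balance} gives $\E(A')\geq\mu+1$, a contradiction. Hence $A$ is a Yang--Mills connection of charge $1$ with $\E(A)<1+\mu$.
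\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $\kappa$ be given by Proposition~\ref{nonzero} for the constant $C_0$ of \eqref{mu}. If $\ell_4\geq\kappa\ell_2$, then $F_{A_*}^+$ vanishes nowhere. Proposition~\ref{general} gives a Yang--Mills connection of charge $1$ and energy less than $3$. Its energy exceeds $1$ by Theorem~\ref{old}. Neither the hypothesis on $\Lambda$ nor equation \eqref{ym} depends on the orientation. Applying the result to the opposite orientation, we obtain a solution of charge $-1$.
\end{proof}

\end{document}
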